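# Interactive Proofs of Proximity for Constraint Satisfaction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which approximation guarantees for constraint satisfaction problems (CSPs) can be certified by an interactive proof of proximity (IPP) of subpolynomial cost in the bounded-degree model. For every CSP, the threshold is the integrality gap curve of the basic linear program. Below this curve, constantly many queries are known to suffice without a prover. We prove that above it every IPP needs $n^{\Omega(1)}$ queries or prover bits. The bound is unconditional and allows private coins and any number of rounds. In particular, distinguishing Max-Cut value $1-\varepsilon$ from $1/2+\varepsilon$ has polynomial cost.

We also determine the verifier's query complexity for bipartiteness up to a factor $\log\log n$. Earlier protocols assumed a rapidly mixing graph. We show that on all bounded-degree graphs, $O(\log n)$ verifier queries and $\widetilde O(\sqrt n)$ honest-prover queries suffice. With polylogarithmic communication, $\Omega(\log n/\log\log n)$ verifier queries are necessary.

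The lower bounds follow from one theorem: interactive proofs cannot detect a noisy planted assignment on a hypergraph of large girth. Its main ingredient is a switching lemma that applies directly to every node of a protocol's game tree.

## 1 Introduction

In an interactive proof of proximity [EKR04, RVW13], a verifier reads a few positions of a large input and asks an untrusted prover for help. That help can be substantial. Testing bipartiteness of an $n$-vertex bounded-degree graph takes $\widetilde\Theta(\sqrt n)$ queries [GR99, GR02], but [RVW13] gave an IPP of polylogarithmic cost for rapidly mixing graphs. Later, [AGR25] obtained a doubly-sublinear IPP (dsIPP), in which the honest prover is also sublinear, again under a mixing promise.

Bipartiteness is the satisfiability problem for Max-Cut. Its $\sqrt n$ testing bound is a case of a theorem of Yoshida [Yos11]: for every CSP, constantly many queries match the guarantee of the basic linear program (LP), and any better guarantee costs $\Omega(\sqrt n)$ queries. The bipartiteness protocol suggests that a prover might remove this barrier in general. We show that a polynomial barrier remains, at the same threshold, as soon as the verifier must tolerate a constant fraction of violated constraints.

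### 1.1 Our Focus: IPPs for Bounded-Degree CSPs

**Our Setting.** Fix a finite set of predicates. An instance has $n$ variables and at least $n$ constraints, and each variable occurs in at most $\Delta$ constraints. In the problem $\mathsf{Gap}_\Delta[\gamma,s]$, the verifier should accept if a $\gamma$ fraction of the constraints can be satisfied. It should reject, against every prover, if at most an $s$ fraction can. We charge for the verifier's $q$ queries and the prover's $c$ bits.

> *For which predicates and which pairs $(\gamma,s)$ is there an IPP with $q+c=n^{o(1)}$? What does bipartiteness cost without a mixing promise?*

**The Benchmark.** Let $\mathrm{opt}(I)$ and $\mathrm{lp}(I)$ be the optimum and the basic LP value of an instance $I$. The integrality gap curve is
$$S(\gamma)=\inf\{\mathrm{opt}(I):\mathrm{lp}(I)\ge\gamma\}.$$

### 1.2 Overview of Results

#### 1.2.1 Bipartiteness

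We begin by removing the mixing promise. Our general lower bound then shows that the resulting verifier is nearly optimal.

**Theorem 1.1** (informal version of Theorem 3.1 and Corollary 6.2). *For constant proximity, bipartiteness of bounded-degree graphs has a one-round IPP with $O(\log n)$ verifier queries, $O(1)$ prover bits and $\widetilde O(\sqrt n)$ honest-prover queries. For a suitable constant degree and proximity, every IPP satisfies $q\log(2cq)=\Omega(\log n)$.*

#### 1.2.2 General CSPs

Our main result is the second part of the following dichotomy. The first part is due to [Yos11].

**Theorem 1.2** (informal version of Theorem 5.1). *For every CSP, if $(\gamma,s)$ lies strictly below the curve $S$, then $\mathsf{Gap}_\Delta[\gamma,s]$ needs only $O(1)$ queries and no prover. If $\gamma<1$ and $(\gamma,s)$ lies strictly above the curve, then for some constant $\Delta$ every IPP has $q+c=n^{\Omega(1)}$.*

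#### 1.2.3 Planted Instances

Both lower bounds use a fixed host instance of logarithmic girth, with one input bit per constraint saying whether it is present. In the null distribution the bits are independent. In the planted distribution they are correlated with a hidden assignment, as an LP solution prescribes, and then perturbed by noise. Theorem 4.2 shows that the best acceptance probability has nearly the same expectation in both cases.

Following [BHN+26], we replace the prover's maximizations by smooth ones. We then differentiate with respect to the noise rate, which gives one term per constraint $e$. To bound that term, we resample the hidden labels of $e$. Because of the noise, this changes only a sparse random set of distant bits.

There are $\Theta(n)$ terms, so the error for $e$ must be small relative to the probability that the verifier queries $e$. We therefore need the probability of each individual transcript to be multiplicatively stable under the resampling, except with exponentially small probability. It is easy to see that a sparse change rarely lowers the value of a game position. The difficulty is that it might raise the value by giving the prover a new strategy. Our switching lemma (Lemma 4.5) controls this event without any induction over rounds.

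### 1.3 Applications

At subpolynomial cost, interaction certifies no better than a random assignment for Max-Cut, Max-2SAT and Unique Games (Corollary 6.1). For Max-Cut, the hard gap of $1-\varepsilon$ versus $1/2+\varepsilon$ is decidable in polynomial time [GW95], so the obstacle is information-theoretic. For bipartiteness, the largest tolerance achievable at polylogarithmic cost lies between $\Omega(1/\log n)$ and $O(\log\log n/\log n)$.

### 1.4 Discussion and Perspectives

**Noise removes the prover's advantage.** The bipartiteness protocol carries a color along a path of length $\Theta(\log n)$. Under noise of rate $\eta$, such a path survives with probability $n^{-\Theta(\eta)}$. Theorem 5.2 shows that every protocol pays a cost of this form.

**Perspectives.** We do not determine the best exponents, or the complexity on the curve $S$ itself. The degree bound in our hard instances depends on the gap. The factor $\log\log n$ in Theorem 1.1 also remains open.

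### 1.5 Further Related Work

**Lower bounds for IPPs.** Limits on protocols with few rounds appear in [RVW13], and [KR15] prove a $\sqrt n$ bound under a cryptographic assumption. The closest work to ours is [BHN+26], which proves an unconditional bound for Forrelation with any number of rounds. See [OP26] for an extension, and [Woo26] for a version for proofs of proximity. The idea of smoothing the game value is from [BHN+26]. They combine it with second-derivative bounds and a Gaussian comparison. Our two distributions agree on every set of fewer than girth-many bits, and we compare them by a different argument. We know of no earlier polynomial IPP lower bound for Max-Cut with gap $1-\varepsilon$ versus $1/2+\varepsilon$.

**Sublinear algorithms for CSPs.** Without a prover, that Max-Cut gap needs $n^{1/2+\Omega_\varepsilon(1)}$ queries [CKK+18]. The basic LP is also the threshold for multi-pass streaming [FMW25]. Turning an LP solution into a planted distribution, as we do in Section 5, goes back to [Yos11].

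**Bipartiteness without mixing.** Fei and Rubinfeld [FR26] showed that walks of logarithmic length suffice for testing on all graphs, and Yoshida [Yos26] gave a tolerant tester. Their analyses contain estimates of the kind needed for soundness in Section 3. We give a short direct proof and add the sublinear prover.

**Switching lemmas.** Moitra, Mossel and Sandon [MMS20] apply Håstad's lemma [Hås86] to broadcasting on trees to obtain bounds for constant-depth circuits. Like them, we view the broadcast process as a percolation [EKPS00]. Switching lemmas for quantum query algorithms and polynomials appear in [AB24, Wan26]. Ours assumes only one-sided fractional certificates and allows arbitrary correlations inside each block.

## 2 Preliminaries

### 2.1 Notation and Definitions

We write $\mathrm{TV}$ for total variation distance and $y^+=\max(y,0)$. A *cycle* of length $j\ge2$ in a hypergraph consists of distinct vertices $v_1,\dots,v_j$ and distinct edges $e_1,\dots,e_j$ with $v_i,v_{i+1}\in e_i$, indices taken modulo $j$. The *girth* is the length of a shortest cycle.

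A CSP is a finite set of satisfiable predicates of arity at most $k$ over a finite alphabet $\Sigma$. A constraint applies a predicate to distinct variables. For an instance $I$, $\mathrm{opt}(I)$ is the largest fraction of constraints satisfied by one assignment.

A solution to the *basic LP* consists of a distribution $\mu_u$ on $\Sigma$ for each variable $u$, and a distribution $\mu_C$ on assignments to the variables of each constraint $C$, whose marginals are the $\mu_u$. Its value is the average over $C$ of $\Pr_{\mu_C}[C\text{ is satisfied}]$. The maximum value is $\mathrm{lp}(I)$.

A query $(v,i)$ returns the $i$-th constraint containing $v$, or $\bot$ if there is none. For graphs it returns the $i$-th neighbor. For a graph $G$ of degree at most $\Delta$, $\mathrm{dist}(G)$ is the least number of edges whose removal makes $G$ bipartite, divided by $\Delta n$.

We use two known results.

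**Fact 2.1** (correlated sampling [KT02, Hol07]). *Any finite family of distributions $(p_u)$ on a finite set has a coupling $z(u)\sim p_u$ with $\Pr[z(u)\ne z(v)]\le2\,\mathrm{TV}(p_u,p_v)$ for all $u,v$.*

**Fact 2.2** ([Yos11, Theorem 1.1]). *For every CSP, $\Delta$ and $\varepsilon>0$, there is a constant-query algorithm that, given an instance $I$ with $n$ variables and $m$ constraints, outputs with probability at least $2/3$ a number between $S(\mathrm{lp}(I)-\varepsilon)\,m-\varepsilon n$ and $\mathrm{opt}(I)\,m$.*

### 2.2 Interactive Proofs of Proximity

The verifier has finitely many private coins and oracle access to the input. It may interleave adaptive queries with any number of rounds of self-delimiting messages. On every input, it makes at most $q\ge1$ queries and receives at most $c\ge1$ bits. Its running time and the length of its own messages are unrestricted. We write $\mathrm{acc}(I)$ for its maximum acceptance probability over all provers.

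**Definition 2.3.** The verifier is an *IPP* for a promise problem if $\mathrm{acc}\ge2/3$ on YES inputs and $\mathrm{acc}\le1/3$ on NO inputs. It is a *dsIPP* if $q=o(n)$ and completeness is achieved by a prover that makes $o(n)$ queries.

## 3 A dsIPP for Bipartiteness

We use the parity-guessing game of [RVW13], with an analysis that needs no mixing. A *step* from a vertex $u$ picks $i\in[2\Delta]$ uniformly. It moves to the $i$-th neighbor of $u$ if there is one, and otherwise stays at $u$. The uniform distribution is stationary. The *parity* of a walk is its number of moves modulo 2.

> **Figure 1: The Parity Protocol**
>
> *Parameters:* $r=\lceil4/\varepsilon\rceil$, $\ell=\lceil162\ln(2n)/\varepsilon^2\rceil$, $\ell'=\lceil1800\,r^2\ell^2\ln(2n)\rceil$, and $K=\Theta(\sqrt n\log r)$ with a large enough constant.
>
> 1. $\mathcal V\to\mathcal P$: take $r$ independent $\ell$-step walks from uniform vertices, and send the first and last vertex $(u_i,v_i)$ of each.
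> 2. $\mathcal P\to\mathcal V$: send one bit for each $i$. The honest prover takes $K$ walks of $\ell'$ steps from each of $u_i$ and $v_i$. If a walk from $u_i$ and a walk from $v_i$ end at the same vertex, it sends the XOR of their parities. Otherwise it sends 0.
> 3. $\mathcal V$: accept if every bit equals the parity of the corresponding walk.

**Theorem 3.1.** *For $\varepsilon\in(0,1)$, the Parity Protocol is an IPP distinguishing bipartite graphs from graphs with $\mathrm{dist}(G)>\varepsilon$. The verifier makes $O(\varepsilon^{-3}\log n)$ queries and sends $O(\varepsilon^{-1}\log n)$ bits. The honest prover makes $\sqrt n\cdot\mathrm{poly}(\varepsilon^{-1}\log n)$ queries and sends $O(1/\varepsilon)$ bits.*

*Proof.* Let $m_j(u)$ be the law of the endpoint and parity of a $j$-step walk from $u$. Write $m_j(u)\oplus y$ for this law with the bit $y$ added to the parity. Put $\tau_j=\sqrt{\ln(2n)/(2j+2)}$. We first show that if $u$ is uniform and one step from $u$ has endpoint $v$ and parity $y$, then
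$$\mathbb E\,\mathrm{TV}\big(m_j(u),\,m_j(v)\oplus y\big)\le3\tau_j. \tag{1}$$

This is a standard entropy argument; see [BDKY15]. Let $(X_j)$ be the stationary walk on (vertex, parity) pairs. Then
$$I(X_1;X_{j+1}\mid X_0)=H(X_{j+1}\mid X_0)-H(X_j\mid X_0).$$
The left side is nonincreasing in $j$ by data processing, and the right sides sum to at most $\ln(2n)$. So both are at most $\ln(2n)/(j+1)$. Pinsker's inequality gives $\mathbb E\,\mathrm{TV}(m_j(v)\oplus y,m_{j+1}(u))\le\tau_j$. A step stays put with probability at least $1/2$, so $\mathbb E\,\mathrm{TV}(m_j(u),m_{j+1}(u))\le2\tau_j$. The triangle inequality gives (1).

**Completeness.** In a bipartite graph, the endpoints of a walk determine its parity. The prover is therefore correct whenever it finds a common endpoint.

Fix $i$, and let $p,p'$ be the endpoint laws of $\ell'$-step walks from $u_i,v_i$. Applying (1) along the verifier's walk gives $\mathbb E\,\mathrm{TV}(p,p')\le3\ell\tau_{\ell'}\le1/(20r)$. So, except with probability $1/(10r)$, the measure $\psi=\min(p,p')$ has mass at least $1/2$. The vertices with $\psi(z)\ge1/(4n)$ then carry mass at least $1/4$.

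Let $A$ be the set of endpoints found so far from $u_i$. While $\psi(A)<1/8$, each walk finds a new such vertex with probability at least $1/8$. By a Chernoff bound, $K$ walks give $\psi(A)\ge1/(8\sqrt n)$ except with probability $1/(10r)$. The walks from $v_i$ then all miss $A$ with probability at most $1/(10r)$. The total error over all $i$ is at most $3/10$.

**Soundness.** Let $g(u,z)$ be the likelier parity of an $\ell$-step walk with endpoints $u,z$. Let $\mathrm{err}(u)$ be the probability that $g$ errs on a walk from $u$. For an edge $uv$, put $d_{uv}=\mathrm{TV}(m_\ell(u),m_\ell(v)\oplus1)$. By (1), the sum of $d_{uv}$ over all edges is at most $3\tau_\ell\Delta n$.

Use Fact 2.1 to draw an $\ell$-step endpoint $z(u)$ for every $u$, and color $u$ by $g(u,z(u))$. If $uv$ is monochromatic, then either $z(u)\ne z(v)$ or $g(u,z(u))=g(v,z(u))$. The first event has probability at most $2d_{uv}$. For the second, draw $(z,y)\sim m_\ell(u)$. Then $g(u,z)=y$ except with probability $\mathrm{err}(u)$, and $g(v,z)=y\oplus1$ except with probability $\mathrm{err}(v)+d_{uv}$. Summing over edges,
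$$\mathrm{dist}(G)\le9\tau_\ell+\mathbb E_u\,\mathrm{err}(u)\le\varepsilon/2+\mathbb E_u\,\mathrm{err}(u).$$
On a NO input, the best guess therefore errs with probability above $\varepsilon/2$. The $r$ parities are independent given the endpoints, so any prover succeeds with probability at most $(1-\varepsilon/2)^r<1/3$.

**Complexity.** The verifier makes at most $r\ell$ queries and sends $2r$ vertices. The prover makes at most $2rK\ell'$ queries and sends $r$ bits. ∎

**Remark 3.2.** A prover that knows an optimal 2-coloring can send the XOR of the colors of $u_i$ and $v_i$. Each step crosses a monochromatic edge with probability $\mathrm{dist}(G)$. This prover thus achieves completeness whenever $\mathrm{dist}(G)\le1/(3r\ell)=\Theta(\varepsilon^3/\log n)$.

## 4 Lower Bounds for Planted Instances

### 4.1 The Planted Model

**Definition 4.1.** A *balanced model* of density $\kappa\in(0,1/2]$ consists of a finite hypergraph with edge set $E$, a finitely supported distribution $\mu_v$ for each vertex, and a function $p_e$ for each edge. The function $p_e$ maps the labels of the vertices of $e$ to $[0,1]$. For independent labels $x_v\sim\mu_v$, we require
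$$\mathbb E[p_e(x)\mid x_v]=\kappa\qquad\text{for all }e\in E\text{ and }v\in e.$$
For $\rho\in[0,1]$, the distribution $\mathcal D_\rho$ draws such labels and declares each edge *open* with probability $\rho$, and *closed* otherwise. It then sets $b_e=1$ with probability $p_e(x)$ if $e$ is open, and with probability $\kappa$ if $e$ is closed. These choices are independent across edges.

The verifier's input is the string $b\in\{0,1\}^E$. Under $\mathcal D_0$ its bits are independent.

**Theorem 4.2** (indistinguishability). *Consider a balanced model of density $\kappa$ and girth greater than $4\ell+2$, for an integer $\ell$. Let $\eta\in(0,1]$ and $\xi\in(0,1/5]$. If a verifier with $q$ queries and $c$ prover bits satisfies*
$$(1-\eta\kappa)^\ell\le\Big(\frac{\xi\eta\kappa}{cq}\Big)^{20},$$
*then $\big|\mathbb E_{\mathcal D_{1-\eta}}\mathrm{acc}(b)-\mathbb E_{\mathcal D_0}\mathrm{acc}(b)\big|\le5\xi$.*

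We prove the theorem in Section 4.5. Throughout this section,
$$\theta=\eta\kappa,\quad R=2c+1,\quad\beta=c/\xi,\quad L=\ln(q/\xi),\quad W=qL,\quad B=3R\beta,\quad T=BW.$$

### 4.2 Smoothing the Game

We use a multiplicative form of the smoothing of [BHN+26], which handles private coins directly. We may assume that the verifier never repeats a query. We may also assume that the prover sends exactly $c$ bits, each preceded by a possibly empty verifier message.

The internal nodes of the game tree are the partial transcripts. A transcript ending with a verifier message is a *prover node*, and the others are *verifier nodes*. The children of an incomplete transcript are its extensions by one verifier message or one prover bit.

A complete transcript $\tau$ has one leaf $\lambda$ for each pair of coins $\omega$ and list of oracle answers on which the verifier, given the prover bits of $\tau$, sends the messages of $\tau$ and accepts. Let $Q_\lambda\subseteq E\times\{0,1\}$ be the set of query–answer pairs of this execution. We delete all nodes with no leaf below them. If nothing remains, then $\mathrm{acc}\equiv0$ and the theorem is trivial. Otherwise the tree is finite, has depth $R$, and does not depend on the input.

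Let $\beta_\tau=\beta$ at prover nodes and $\beta_\tau=1$ at verifier nodes. For $t\in[-L,0]^{E\times\{0,1\}}$, define
$$f_\lambda(t)=\ln\Pr[\omega]+\sum_{(e,a)\in Q_\lambda}t_{e,a},\qquad f_\tau(t)=\frac1{\beta_\tau}\ln\sum_{\tau'\text{ child of }\tau}\exp\big(\beta_\tau f_{\tau'}(t)\big),$$
and let $Z(t)=\exp(f_{\rm root}(t))$. An input $b$ is encoded by $t(b)_{e,a}=0$ if $b_e=a$, and $t(b)_{e,a}=-L$ otherwise.

Consider the random descent that moves from $\tau$ to its child $\tau'$ with probability $\exp(\beta_\tau(f_{\tau'}(t)-f_\tau(t)))$. Let $\nu_t(\lambda)$ be $Z(t)$ times the probability that the descent from the root ends at $\lambda$. Write $\nu_*$ for $\nu_t$ at $t=(-L,\dots,-L)$.

**Lemma 4.3.**

1. *$\mathrm{acc}(b)\le Z(t(b))\le\mathrm{acc}(b)+4\xi\le2$.*
2. *Every node function is convex and nondecreasing, and its partial derivatives sum to at most $q$.*
3. *$\partial_{e,a}Z(t)=\sum_{\lambda:(e,a)\in Q_\lambda}\nu_t(\lambda)$.*
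4. *If every node function on the path to $\lambda$ differs by at most $\delta$ between $t$ and $t'$, then $\nu_{t'}(\lambda)\ge e^{-B\delta}\nu_t(\lambda)$.*
5. *$\nu_t(\lambda)\le e^T\nu_*(\lambda)$ for all $t$ and $\lambda$, and $\sum_\lambda\nu_*(\lambda)\le2$.*

*Proof.* The values $e^{f}$ are added at verifier nodes and combined by the $\ell_\beta$ norm at prover nodes. Let $Z_\infty$ be the root value at $t(b)$ when these norms are replaced by maxima. There are $c$ levels of prover nodes, each node with at most two children. Hence $Z_\infty\le Z(t(b))\le2^{c/\beta}Z_\infty\le(1+\xi)Z_\infty$.

By backward induction, $Z_\infty$ is the maximum, over deterministic provers, of the sum of $e^{f_\lambda}$ over the leaves compatible with that prover. Once the prover and $\omega$ are fixed, the verifier is a decision tree of depth at most $q$. Apart from the factor $\Pr[\omega]$, a branch with $j$ wrong answers has weight $e^{-Lj}$. The true branch has weight 1, and all branches together have weight at most $(1+e^{-L})^q\le1+2\xi$. So $\mathrm{acc}(b)\le Z_\infty\le\mathrm{acc}(b)+2\xi$, which gives item 1.

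Log-sum-exp preserves convexity and monotonicity. By the chain rule, $\partial_{e,a}f_\tau$ is the probability that the descent from $\tau$ ends at a leaf with $(e,a)\in Q_\lambda$. This gives items 2 and 3.

For item 4, write $\ln\nu_t(\lambda)=f_{\rm root}+\sum\beta_\tau(f_{\tau'}-f_\tau)$, summed over the $R$ steps of the path. This quantity changes by at most $(1+2R\beta)\delta\le B\delta$.

By item 2, each node function varies by at most $W$ over its domain, so item 4 gives $\nu_t\le e^T\nu_*$. Finally, $\sum_\lambda\nu_*(\lambda)=Z(-L,\dots,-L)\le2$ by monotonicity and item 1. ∎

### 4.3 A Switching Lemma for Fractional Certificates

Call a real function $f$ on binary strings *$W$-certified* if, for every $z$, there is a nonnegative measure $w_z$ on the coordinates, of total mass at most $W$, such that
$$f(z')\ge f(z)-w_z(\{e:z'_e\ne z_e\})\qquad\text{for all }z'.$$
Every node function $f_\tau$ is $W$-certified as a function of any subset of the input bits, with the other coordinates of $t$ fixed. Indeed, by Lemma 4.3(2) we can take $w_z(e)=L(\partial_{e,0}f_\tau+\partial_{e,1}f_\tau)$, evaluated at the encoding of $z$.

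**Definition 4.4.** Let $E_1,\dots,E_M$ be disjoint blocks of coordinates. For each $i$, let $Y_i=(Y_i(a))_{a\in\Sigma_i}$ be a random finite tuple of strings in $\{0,1\}^{E_i}$. Let $S_i$ be the set of coordinates on which these strings do not all agree. For $\sigma\in\prod_i\Sigma_i$, let $Y(\sigma)$ be the concatenation of the strings $Y_i(\sigma_i)$.

For fixed $\sigma$ and random $\sigma'$, the triple $(Y,\sigma,\sigma')$ is *$\alpha$-sparse* if $Y_1,\dots,Y_M,\sigma'$ are independent and, for all $i$, $a\in\Sigma_i$ and $e\in E_i$,
$$\Pr[e\in S_i\mid Y_i(a)]\le\alpha\qquad\text{and}\qquad\Pr[\sigma'_i\ne\sigma_i]\le\alpha.$$

No independence is assumed inside a block or among the entries of $\sigma'$.

**Lemma 4.5** (switching lemma). *Let $f$ be $W$-certified, $\delta\in(0,1)$, and $J$ a positive integer. Let $(Y,\sigma,\sigma')$ be $\alpha$-sparse with $\alpha\le\delta^2/(4J^2W)$. Then, with probability at least $1-2^{1-J}$ over $Y$,*
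$$\Pr_{\sigma'}\big[\,|f(Y(\sigma'))-f(Y(\sigma))|>\delta\,\big]\le2\delta.$$

*Proof.* For every $Y$, the blocks with $\sigma'_i\ne\sigma_i$ have expected $w_{Y(\sigma)}$-mass at most $\alpha W$. So $f$ drops by more than $\delta$ with probability at most $\alpha W/\delta\le\delta$.

Say that $\sigma'$ *raises* $f$ if $f(Y(\sigma'))>f(Y(\sigma))+\delta$. Call $Y$ *bad* if this happens with probability greater than $\delta$. It remains to show that $\Pr[Y\text{ is bad}]\le2^{1-J}$.

Draw independent copies $\sigma^1,\dots,\sigma^J$ of $\sigma'$, and put
$$U_j=\{i:\sigma^j_i\ne\sigma_i\},\qquad K_j=U_j\setminus\bigcup_{j'\ne j}U_{j'}.$$
The sets $K_j$ are disjoint. For $A\subseteq[J]$, let $z_A$ be the string whose block $i$ is $Y_i(\sigma^j_i)$ if $i\in K_j$ for some $j\in A$, and $Y_i(\sigma_i)$ otherwise. Thus $z_\emptyset=Y(\sigma)$. We estimate in two ways the probability of the event
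$$\mathcal E:\qquad f(z_A)>f(z_\emptyset)+\delta/2\quad\text{for every nonempty }A\subseteq[J].$$

**Lower bound.** Fix a bad $Y$. All $J$ copies raise $f$ with probability at least $\delta^J$. Conditioned on this, the copies remain independent, and $\Pr[i\in U_j]\le\alpha/\delta$. Hence
$$\sum_j\ \sum_{j'\ne j}\ \sum_{i\in U_{j'}}w_{Y(\sigma^j)}(E_i)$$
has conditional expectation at most $J^2W\alpha/\delta\le\delta/4$. With conditional probability at least $1/2$, it is at most $\delta/2$.

Suppose it is. For $j\in A$, the strings $z_A$ and $Y(\sigma^j)$ differ only in blocks from $\bigcup_{j'\ne j}U_{j'}$. So $f(z_A)\ge f(Y(\sigma^j))-\delta/2>f(z_\emptyset)+\delta/2$, and $\mathcal E$ holds. Therefore
$$\Pr[\mathcal E]\ge\tfrac12\,\delta^J\,\Pr[Y\text{ is bad}].$$

**Upper bound.** Now fix the copies and let $Y$ be random. Put $S^{(j)}=\bigcup_{i\in K_j}S_i$. The strings $z_A$ and $z_\emptyset$ differ only inside $\bigcup_{j\in A}S^{(j)}$. So on $\mathcal E$, every nonempty $A$ contains an index $j$ with $w_{z_A}(S^{(j)})>\delta/(2J)$. Starting from $[J]$ and removing such indices one at a time, we get an ordering $j_1,\dots,j_J$ such that
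$$w_{z_{A_r}}\big(S^{(j_r)}\big)>\frac\delta{2J}\quad\text{for all }r\in[J],\qquad\text{where }A_r=\{j_r,\dots,j_J\}. \tag{2}$$

Fix an ordering and an index $r$. Reveal $z_{[J]}$, together with the whole tuples $Y_i$ for $i\in K_{j_1}\cup\dots\cup K_{j_{r-1}}$. This determines $z_{A_r}$ and whether the first $r-1$ inequalities in (2) hold. For $i\in K_{j_r}$, only the single string $Y_i(\sigma_i^{j_r})$ has been revealed. By sparsity and independence, each coordinate lies in $S^{(j_r)}$ with conditional probability at most $\alpha$. By Markov's inequality, the $r$-th inequality holds with conditional probability at most $2JW\alpha/\delta$. Summing over orderings,
$$\Pr[\mathcal E]\le J!\,(2JW\alpha/\delta)^J\le(\delta/2)^J.$$
Comparing the two bounds completes the proof. ∎

### 4.4 Resampling the Labels of an Edge

**Lemma 4.6.** *Suppose the girth exceeds $4\ell+2$. Let $\rho\le1-\eta$, $\alpha=(1-\theta)^\ell$ and $e\in E$. There is a joint distribution of labels $x_e$ for the vertices of $e$ and strings $b,b'\in\{0,1\}^{E\setminus\{e\}}$ such that:*

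1. *$(x_e,b)$ is distributed as under $\mathcal D_\rho$.*
2. *$b'$ has the same law as $b$ and is independent of $x_e$.*
3. *Conditioned on any value of a certain random variable $\mathcal T$, there is an $\alpha$-sparse triple $(Y,\sigma,\sigma')$ such that $b=Y(\sigma)$ and $b'=Y(\sigma')$ on its blocks. Outside the blocks, $b$ and $b'$ equal the same fixed string.*

*Proof.* Under $\mathcal D_\rho$, the states of the edges are independent given all labels and bits. By Bayes' rule, each edge is then closed with probability at least $(1-\rho)\min(\kappa,1-\kappa)\ge\theta$. Hence
$$\Pr[\,\ell\text{ given edges are all open}\mid\text{all labels and bits}\,]\le\alpha. \tag{3}$$

**The neighborhood of $e$.** Delete $e$, and define the *depth* of a vertex as its distance from the vertices of $e$. Vertices of depth greater than $2\ell$, including unreachable ones, are *outer*. An edge is a *tree edge* if its smallest depth is below $2\ell$, a *boundary edge* if that depth is exactly $2\ell$, and *outer* otherwise.

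By the girth assumption, the tree edges form disjoint hypertrees rooted at the vertices of $e$. Each tree edge has one parent vertex, and its other vertices are children one level deeper. Each boundary edge has exactly one vertex that is not outer.

**The construction.** Sample the outer labels and the bits of outer edges as in $\mathcal D_\rho$. Then make the following choices independently for each edge.

- For a tree edge, sample its state, and independently a bit of mean $\kappa$. For each possible parent label $a$, sample child labels from their law under $\mathcal D_\rho$ given the state, the bit and $a$. If the edge is closed, this law does not depend on $a$, and we use the same sample for all $a$.
- For a boundary edge $e'$, sample a uniform threshold in $[0,1]$. Its bit will be 1 if the threshold is at most $\kappa+\rho(p_{e'}(x)-\kappa)$.

Given these choices, any labeling of the roots propagates down the trees and determines all bits. Draw two root labelings $x_e,x'_e$ from $\prod_{v\in e}\mu_v$, independently of each other and of the choices. Let $b,b'$ be the resulting strings.

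By the balance condition, under $\mathcal D_\rho$ the state, bit and parent label of a tree edge are independent, and the bit has mean $\kappa$. So the construction samples $\mathcal D_\rho$ from the roots downward. This proves item 1. Item 2 follows because $b'$ is built in the same way without using $x_e$.

**Sparsity.** For each vertex $i$ of depth $\ell$, let $E_i$ consist of the tree and boundary edges below $i$. Let $Y_i(a)$ be their bits when $i$ has label $a\in\mathrm{supp}\,\mu_i$. Let $\sigma,\sigma'$ be the labels at depth $\ell$ produced by $x_e,x'_e$. Let $\mathcal T$ consist of the outer labels, the bits outside the blocks, and $\sigma$. The bits outside the blocks are common to $b$ and $b'$.

Given $\mathcal T$, the tuples $Y_i$ and $\sigma'$ are independent, because they depend on disjoint sets of choices and $\mathcal T$ involves no choice made inside a block.

A closed tree edge makes the labels below it independent of the labels fed in above it. So $\sigma'_i\ne\sigma_i$ requires the $\ell$ edges from the root to $i$ to be open. By (3), this has probability at most $\alpha$ given $\mathcal T$.

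Similarly, an edge in $S_i$ must be a boundary edge joined to $i$ by $\ell$ open tree edges. Given $\mathcal T$, the string $Y_i(a)$ and the states of the tree edges in $E_i$ are distributed as under $\mathcal D_\rho$ conditioned on $x_i=a$ and on the outer labels. So (3) gives $\Pr[e'\in S_i\mid Y_i(a),\mathcal T]\le\alpha$ for every $e'\in E_i$. ∎

### 4.5 Proof of Theorem 4.2

Let $\Phi(\rho)=\mathbb E_{\mathcal D_\rho}Z(t(b))$. By Lemma 4.3(1), it suffices to show that $|\Phi'(\rho)|\le\xi$ for all $\rho\in[0,1-\eta]$.

**Parameters.** Set $\delta=\xi\theta/(24T)$ and $J=\lceil3T+\log_2(16/\xi)\rceil$. Let $N=cq/(\xi\theta)\ge10$. Then $W\le N^2$, $T\le3N^2$, $J\le10N^2$ and $\delta\ge1/(72N^3)$. Hence $4J^2W/\delta^2\le N^{20}$. By hypothesis $\alpha=(1-\theta)^\ell\le N^{-20}$, so Lemma 4.5 applies.

**The derivative.** For $s\in[-L,0]$, let $t(b;e,a,s)$ agree with $t(b)$ away from $e$, and have $t_{e,a}=s$ and $t_{e,1-a}=-L$. Define
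$$h_{e,a}(b)=Z(t(b;e,a,0))-Z(t(b;e,a,-L))=\int_{-L}^0\ \sum_{\lambda:(e,a)\in Q_\lambda}\nu_{t(b;e,a,s)}(\lambda)\,ds. \tag{4}$$
This is nonnegative and does not depend on $b_e$. The point $t(b;e,a,-L)$ is the same for both values of $a$. So changing $b_e$ from 0 to 1 changes $Z$ by $h_{e,1}-h_{e,0}$. Given the labels, the bits are independent with means $\kappa+\rho(p_e(x)-\kappa)$. Hence
$$\Phi'(\rho)=\sum_e\mathbb E\big[(p_e(x)-\kappa)\,(h_{e,1}(b)-h_{e,0}(b))\big].$$

For each $e$, use the coupling of Lemma 4.6. Since $b'$ is independent of $x_e$, we have $\mathbb E[(p_e(x)-\kappa)h_{e,a}(b')]=0$. Since $b$ and $b'$ have the same law,
$$|\Phi'(\rho)|\le\sum_{e,a}\mathbb E\,|h_{e,a}(b)-h_{e,a}(b')|=2\sum_{e,a}\mathbb E\,\big(h_{e,a}(b)-h_{e,a}(b')\big)^+. \tag{5}$$

**Total weight.** The function $Z$ is convex, so $h_{e,a}(b)\le L\,\partial_{e,a}Z(t(b))$ whenever $b_e=a$. Given the other bits, $b_e=a$ has probability at least $\theta$. By Lemma 4.3(1–2),
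$$\sum_{e,a}\mathbb E\,h_{e,a}(b)\le\frac L\theta\,\mathbb E\sum_{e,a}\partial_{e,a}Z(t(b))\le\frac{2W}\theta. \tag{6}$$

**Stability of one leaf.** Fix $e,a,s$ and $\lambda$. Put $X=\nu_{t(b;e,a,s)}(\lambda)$ and $X'=\nu_{t(b';e,a,s)}(\lambda)$. Condition on $\mathcal T$, so that $X$ depends only on $Y$. Apply Lemma 4.5 to each of the $R+1\le B$ node functions on the path to $\lambda$.

Except with probability $2B\,2^{-J}$ over $Y$, its conclusion holds for all of them. For such $Y$, with probability at least $1-2B\delta$ over $\sigma'$, none of them changes by more than $\delta$. In that case $X'\ge(1-B\delta)X$ by Lemma 4.3(4). In all cases, $(X-X')^+\le X\le e^T\nu_*(\lambda)$. Thus
$$\mathbb E\,(X-X')^+\le3B\delta\,\mathbb EX+2B\,2^{-J}e^T\nu_*(\lambda).$$

**Conclusion.** Sum this bound over $e$, $a$ and the leaves in (4), and integrate over $s$. Each leaf occurs for at most $q$ pairs $(e,a)$, so the factors $\nu_*(\lambda)$ contribute at most $2qL=2W$ in total. By (5) and (6),
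$$|\Phi'(\rho)|\le\frac{12T\delta}\theta+8Te^T2^{-J}\le\frac\xi2+\frac\xi2,$$
where we used $Te^T\le8^T$. ∎

## 5 A Dichotomy for Constraint Satisfaction

Fix a CSP with integrality gap curve $S$.

**Theorem 5.1** (dichotomy). *Let $0\le s<\gamma\le1$.*

1. *If $s<S(\gamma')$ for some $\gamma'<\gamma$, then for every $\Delta$, $\mathsf{Gap}_\Delta[\gamma,s]$ is decidable with $O(1)$ queries and no prover.*
2. *If $s>S(\gamma')$ for some $\gamma'\in(\gamma,1]$, then there are $\Delta$ and $a>0$ such that, for all large $n$, every IPP for $\mathsf{Gap}_\Delta[\gamma,s]$ has $q+c\ge n^a$.*

Since $S$ is nondecreasing, the only pairs with $\gamma<1$ that remain are those with $S(\gamma^-)\le s\le S(\gamma^+)$, which form the curve itself. The next theorem treats completeness equal or close to 1.

**Theorem 5.2** (nearly satisfiable instances). *Suppose $S(1)<s<1$. There are $\Delta$ and $a>0$ such that, for all large $n$ and every $\varepsilon\in[0,1-s)$, every IPP for $\mathsf{Gap}_\Delta[1-\varepsilon,s]$ satisfies*
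$$c\,q^2\ge a\,n^{\,a\max(\varepsilon,\,1/q)}.$$

### 5.1 The Hard Instances

Let $I$ be an instance with variable set $U$ and $r$ constraints, and fix an optimal LP solution. Choose $\kappa\in(0,1/2]$ small enough that
$$p_C(y)=\kappa\,\frac{\mu_C(y)}{\prod_{u\in C}\mu_u(y_u)}\le1$$
for every constraint $C$ and every $y$ with nonzero denominator. The marginal conditions of the LP say exactly that $p_C$ satisfies the balance condition of Definition 4.1.

For an instance $H$ with constraint set $E$ and for $b\in\{0,1\}^E$, let $H_b$ keep the constraints with $b_e=1$.

**Lemma 5.3.** *For every $\zeta\in(0,1/10)$ there are $\Delta$ and $a_0>0$ with the following property. For all large $n$, there is an $n$-variable instance $H$ of degree at most $\Delta$ and girth greater than $4\ell+2$, where $\ell\ge a_0\ln n$. Its hypergraph carries a balanced model of density $\kappa$ for which the following hold with probability $1-o(1)$, uniformly in $\rho$:*

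1. *Under $\mathcal D_\rho$, the instance $H_b$ has at least $\kappa|E|/2\ge n$ constraints, and $\mathrm{opt}(H_b)\ge\rho\,\mathrm{lp}(I)-2\zeta$.*
2. *Under $\mathcal D_0$, $\mathrm{opt}(H_b)\le\mathrm{opt}(I)+4\zeta$.*

*Moreover, if $\mathrm{lp}(I)=1$, then the labels $x$ satisfy every open constraint of $H_b$.*

*Proof.* Let $N=\lfloor n/|U|\rfloor$. Take the variables $U\times[N]$, padded with isolated variables. For each constraint of $I$, create $dN$ independent copies, where $d$ is a large constant. In each copy, replace every variable $u$ by $(u,i)$ for a fresh uniform $i\in[N]$. This gives $m_0=rdN$ constraints.

For a fixed assignment, the expected satisfied fraction equals the expected value in $I$ of the assignment that reads each $u$ from a random $(u,i)$. This is at most $\mathrm{opt}(I)$. For large $d$, Hoeffding's inequality and a union bound show that, with probability $1-o(1)$, no assignment satisfies more than an $\mathrm{opt}(I)+\zeta$ fraction.

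Set $\Delta=\lceil4krd/\zeta\rceil$ and $g=\lfloor\ln N/(2\ln(rdk^2))\rfloor$. Delete every constraint that contains a variable of degree above $\Delta$ or lies on a cycle of length at most $g$. By Markov's inequality, a given constraint is deleted for the first reason with probability at most $krd/\Delta\le\zeta/4$. The expected number of cycles of length $j$ is at most $(m_0k^2/N)^j$, so the second reason accounts for at most $g^2\sqrt N=o(m_0)$ deletions in expectation. Hence there is an outcome in which the bound on assignments holds and at most $\zeta m_0$ constraints are deleted.

Let $H$ be the resulting instance, and put $\ell=\lfloor(g-2)/4\rfloor$. Then $\mathrm{opt}(H)\le\mathrm{opt}(I)+2\zeta$. The original of a uniform constraint of $H$ is within total variation distance $\zeta$ of a uniform constraint of $I$. We take $d$ large enough that $|E|\ge n(1+\ln|\Sigma|)/(\zeta\kappa)^2$.

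Give $(u,i)$ the distribution $\mu_u$, and give each copy of $C$ the function $p_C$. Under $\mathcal D_\rho$, the expected number of constraints in $H_b$ is $\kappa|E|$. The expected number of them satisfied by $x$ is at least $\rho\kappa(\mathrm{lp}(I)-\zeta)|E|$. Both counts have variance $O(|E|)$, because disjoint constraints contribute independently. Chebyshev's inequality gives item 1.

Under $\mathcal D_0$, a fixed assignment satisfies more than $\kappa(\mathrm{opt}(H)+\zeta)|E|$ constraints of $H_b$ with probability at most $\exp(-2\zeta^2\kappa^2|E|)$. A union bound, with the concentration of the number of constraints, gives item 2.

Finally, if $\mathrm{lp}(I)=1$, then each $p_C$ vanishes on assignments that violate $C$. ∎

### 5.2 Proofs of the Theorems

A query to $H_b$ can be answered with $\Delta$ queries to $b$. Suppose that a verifier for the CSP satisfies
$$\mathbb E_{\mathcal D_{1-\eta}}\mathrm{acc}(H_b)\ge0.6\qquad\text{and}\qquad\mathbb E_{\mathcal D_0}\mathrm{acc}(H_b)\le0.34. \tag{7}$$
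Then the hypothesis of Theorem 4.2 must fail for $\xi=1/20$ and $\Delta q$ queries. Rearranging gives
$$cq\ge\frac{\eta\kappa}{20\Delta}\,n^{a_0\eta\kappa/20}. \tag{8}$$

*Proof of Theorem 5.1.* For part 1, apply Fact 2.2 with $\varepsilon<\min\{\gamma-\gamma',(S(\gamma')-s)/2\}$. Since $m\ge n$, its output is at least $(S(\gamma')-\varepsilon)m$ on YES inputs and at most $sm$ on NO inputs. Sampling constantly many variables estimates $m$ to any fixed relative error. With constant repetition, this separates the two cases.

For part 2, choose $I$ with $\mathrm{lp}(I)\ge\gamma'$ and $\mathrm{opt}(I)<s$. Choose $\zeta$ with $\mathrm{opt}(I)+4\zeta\le s$ and $\gamma'-3\zeta\ge\gamma$, and let $\eta=\zeta$. By Lemma 5.3, with probability $1-o(1)$, $H_b$ is a YES input under $\mathcal D_{1-\eta}$ and a NO input under $\mathcal D_0$. So (7) holds, and (8) gives the claim. ∎

*Proof of Theorem 5.2.* Choose $I$ and $\zeta$ with $\mathrm{lp}(I)=1$ and $\mathrm{opt}(I)+4\zeta\le s$. The second inequality of (7) holds as before. We prove the first for $\eta=\max(\varepsilon,1/q)/(100\Delta)$.

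*Case 1: $\varepsilon\ge1/q$.* Under $\mathcal D_{1-\eta}$, the labels violate only closed constraints of $H_b$, whose expected number is $\eta\kappa|E|$. With probability at least $0.98$, there are at most $50\eta\kappa|E|\le\varepsilon\kappa|E|/2$ of them. So $H_b$ is a YES input with probability at least $0.98-o(1)$, and the expected value of $\mathrm{acc}$ exceeds $0.6$.

*Case 2: $\varepsilon<1/q$.* We let the prover play its strategy for a nearby input. This device goes back to [FS88], and is used for IPPs in [KR15] and [CMP26]. Draw $b$ from $\mathcal D_1$, so that $H_b$ is a satisfiable YES input with probability $1-o(1)$. Replace each bit, independently with probability $\eta$, by a fresh bit of mean $\kappa$. The result $\tilde b$ has law $\mathcal D_{1-\eta}$.

On input $H_{\tilde b}$, run the optimal prover for $H_b$. With the same coins, the two executions coincide unless the execution on $b$ reads a replaced bit. That has probability at most $\eta\Delta q=0.01$. So the expected value of $\mathrm{acc}$ is at least $2/3-0.01-o(1)\ge0.6$.

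In both cases (8) holds. Using $\eta\ge1/(100\Delta q)$ in its leading factor proves the theorem. ∎

## 6 Applications

**Corollary 6.1** (approximation). *For every sufficiently small constant $\varepsilon>0$, there is a degree bound for which every IPP for each of the following gaps has $q+c=n^{\Omega(1)}$:*

- *$1-\varepsilon$ versus $1/2+\varepsilon$ for Max-Cut;*
- *$1-\varepsilon$ versus $3/4+\varepsilon$ for Max-2SAT;*
- *$1-\varepsilon$ versus $1/|\Sigma|+\varepsilon$ for Unique Games over a fixed alphabet $\Sigma$.*

*Proof.* Each predicate involved has a distribution on satisfying assignments with uniform marginals, so every instance has LP value 1. Large cliques have Max-Cut value tending to $1/2$. The four clauses on two variables have value $3/4$. The $|\Sigma|$ cyclic shift constraints on two variables have value $1/|\Sigma|$. Apply Theorem 5.1(2) with $\gamma'=1$. ∎

**Corollary 6.2** (bipartiteness). *There are constants $\Delta$ and $\varepsilon_{\rm f}>0$ with the following property. Consider an IPP that accepts graphs with $\mathrm{dist}(G)\le\varepsilon_{\rm c}$ and rejects graphs with $\mathrm{dist}(G)>\varepsilon_{\rm f}$, where $0\le\varepsilon_{\rm c}<\varepsilon_{\rm f}$. Then*
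$$q\log(2cq)=\Omega(\log n)\qquad\text{and}\qquad\log(2cq)=\Omega(\varepsilon_{\rm c}\log n).$$

*Proof.* Apply Theorem 5.2 to Max-Cut with $s=3/4$ and $\varepsilon=\varepsilon_{\rm c}$, and let $\varepsilon_{\rm f}=1/(5\Delta)$. The hard instances have girth above 2, so they are simple graphs. YES inputs have $\mathrm{dist}(G)\le\varepsilon_{\rm c}$. NO inputs have at least $n/4$ uncut edges under every coloring, so $\mathrm{dist}(G)>\varepsilon_{\rm f}$. Taking logarithms in Theorem 5.2 gives both bounds. ∎

In particular, a constant-query verifier for bipartiteness needs $n^{\Omega(1)}$ prover bits. With polylogarithmic communication, the $O(\log n)$ queries of Theorem 3.1 are optimal up to a factor $O(\log\log n)$. Among protocols of polylogarithmic cost, the tolerance of Remark 3.2 is optimal up to the same factor.

## AI disclosure

The results, proofs and text of this paper were produced by an AI system (Claude).
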